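# The Shafarevich conjecture for subvarieties of algebraic tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Shafarevich conjecture for nondegenerate hypersurfaces in algebraic tori, for every Newton polytope, and its extension to subvarieties of any codimension. We also extend the Birch–Merriman–Győry theorem on polynomials with given discriminant to any number of variables. The Diophantine input is the Ru–Vojta inequality, applied on étale covers of parameter spaces.

## 1. Introduction

Let $k$ be a number field, $S$ a finite set of places containing the archimedean ones, and $\mathcal O_S$ the ring of $S$-integers. Let $T=\mathbb G_m^r$, with coordinates $u_1,\dots,u_r$.

Let $f\in\mathcal O_S[u_1^{\pm1},\dots,u_r^{\pm1}]$ have Newton polytope $\Delta$. For a face $\Gamma$ of $\Delta$, including the vertices and $\Delta$ itself, let $f_\Gamma$ be the part of $f$ supported on $\Gamma$. We say that $f$ has *good reduction outside $S$* if it is nondegenerate modulo every prime $\mathfrak p\notin S$. This means that, for every $\Gamma$, the polynomial $f_\Gamma$ and its partial derivatives have no common zero in $T(\overline{\mathbb F}_{\mathfrak p})$. The Shafarevich conjecture for hypersurfaces in tori [Ji] predicts that, for fixed $\Delta$, these hypersurfaces are finite in number up to translation.

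### Previous results

Lawrence and Sawin [LS] proved the analogue for hypersurfaces in abelian varieties, with a numerical restriction in dimension three. Krämer and Maculan [KM] treated subvarieties of abelian varieties with ample normal bundle, under numerical conditions.

For tori, the best result I know is that of Ji [Ji]. He proves finiteness for primitive hypersurfaces when $\Delta$ satisfies a big monodromy hypothesis and certain inequalities on Hodge numbers. He verifies these for large boxes with a corner removed, in dimension $r\ge 500000$. For more general polytopes, Chiu [Ch] bounds the number of examples of bounded height subpolynomially.

### New results

**Theorem 1.** *Let $\Delta\subset\mathbb R^r$ be any lattice polytope of dimension at least $2$. Up to $f(u)\mapsto cf(tu)$, with $c\in\mathcal O_S^\times$ and $t\in T(\mathcal O_S)$, only finitely many Laurent polynomials with Newton polytope $\Delta$ have good reduction outside $S$.*

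The case $\dim\Delta=1$ is a classical consequence of the unit equation. Theorem 1 is a special case of the following result.

**Theorem 2.** *Let $P$ be a smooth projective toric variety over $\mathbb Z$ with torus $T$, and fix a Hilbert polynomial. Consider the closed subschemes of $P_{\mathcal O_S}$ with this Hilbert polynomial that are smooth over $\mathcal O_S$, and whose geometric fibres are connected and transversal to all torus orbits. They form finitely many $T(\mathcal O_S)$-orbits.*

For hypersurfaces in projective space, Shafarevich finiteness is known in Hodge level at most one [JL1] and for some special families. Lawrence and Venkatesh [LV] proved non-density when the dimension and the degree are very large. I do not settle that conjecture. The method does give finiteness statements in all dimensions and degrees once a hyperplane section is controlled.

For a polynomial $f$ of degree $d$ in $n$ variables, let $f_d$ be its leading form and $X_f\subset\mathbb P^n$ the hypersurface defined by its homogenization.

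**Theorem 3.** *Let $n\ge2$ and $d\ge3$. Consider the polynomials $f\in\mathcal O_S[x_1,\dots,x_n]$ of degree $d$ for which $X_f$ is a smooth hypersurface over $\mathcal O_S$.*

1. *Those with a given leading form of nonzero discriminant form finitely many orbits under $f\mapsto\varepsilon^{-d}f(\varepsilon x+b)$, with $\varepsilon\in\mathcal O_S^\times$ and $b\in\mathcal O_S^n$.*
2. *Those for which $f_d$ defines a smooth hypersurface over $\mathcal O_S$, and whose critical points over $\overline{\mathbb Q}$ are nondegenerate, are finite in number up to scalars and affine changes of variables over $\overline{\mathbb Q}$.*

The condition on critical points in (2) concerns only the generic fibre. It excludes an explicit proper closed subset, independent of $k$ and $S$.

**Corollary 4.** *Let $n\ge2$ and $d\ge3$.*

1. *Fix a form $h\in\mathbb Z[x_1,\dots,x_n]$ of degree $d$ with nonzero discriminant, and an integer $\delta\neq0$. Up to translation by $\mathbb Z^n$, only finitely many $f\in\mathbb Z[x_1,\dots,x_n]$ have leading form $h$ and a homogenization of discriminant $\delta$.*
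2. *Consider the forms $F\in\mathcal O_S[x_0,\dots,x_n]$ of degree $d$ such that $F(x_0,\dots,x_j,0,\dots,0)$ defines a smooth hypersurface in $\mathbb P^j_{\mathcal O_S}$ for $2\le j\le n$. They define finitely many hypersurfaces up to $\mathrm{PGL}_{n+1}(k)$.*

In one variable, (1) goes back to Birch–Merriman [BM] and Győry [Gy]. Part (2) covers surfaces of any degree in $\mathbb P^3$ that have good reduction together with one plane section. None of our results is effective.

### Method

Ru and Vojta [RV], building on Autissier's filtration [Au], bound approximation to divisors in terms of an average order of vanishing $\beta$. We show that $\beta$ tends to infinity when a boundary divisor splits into many components in étale covers. A dense set of integral points therefore forces some local monodromy to be central (§2). Central monodromy splits a Mellin transform according to the valuations of critical points (§3). In our families such a splitting is impossible (§§4–5).

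Passing to covers in order to split a divisor is an idea of Corvaja–Zannier [CZ] and Faltings [Fa]; for related uses of covers see [MR, AM]. Twisting by all characters, so as to treat every subvariety of a parameter space, comes from [LS]. The algebraic Mellin transform is that of Loeser and Sabbah [LoS].

## 2. Integral points and central monodromy

Unless stated otherwise, varieties are quasi-projective over $\overline{\mathbb Q}\subset\mathbb C$. A set $\Sigma\subset Z(\overline{\mathbb Q})$ is *integral* if it consists of $\mathcal O_S$-points of a model of $Z$, for some $k$ and $S$.

We use the following standard facts. Integrality is preserved by images, by intersection with closed subvarieties, and by preimages under finite étale maps (Chevalley–Weil). It is also preserved by lifting through a proper birational morphism, over the locus where that morphism is an isomorphism. Regular functions have bounded denominators on the $\mathcal O_S$-points of a model. If $D$ is supported on the boundary of a compactification, then $h_D=m_S(\cdot,D)+O(1)$ on $\Sigma$.

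For a big divisor $L$ and a nonzero effective Cartier divisor $E$ on a projective variety $Y$, put
$$\beta(L,E)=\liminf_{N\to\infty}\frac{\sum_{m\ge1}h^0(NL-mE)}{N\,h^0(NL)}.$$

**Theorem** (Ru–Vojta [RV, General Theorem]). *Let $Y$, $L$ and $E_1,\dots,E_q$ be defined over $k$. Suppose that the $E_j$ intersect properly, for instance that they are pairwise disjoint. For every $\epsilon>0$,*
$$\sum_j\beta(L,E_j)\,m_S(y,E_j)\le(1+\epsilon)h_L(y)+O(1)$$
*for all $y\in Y(k)$ outside a proper closed subset.*

Let $W$ be a smooth irreducible projective variety of dimension $n\ge1$. Let $U\subset W$ be the complement of a simple normal crossings divisor, and let $D$ be a component of that divisor. For a connected finite étale cover $U'\to U$, let $\rho:Y\to W$ be the normalization of $W$ in $U'$. Call $D$ *thin* if the number of irreducible components of $\rho^{-1}(D)$ is unbounded as $U'$ varies.

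**Lemma 2.1.** *Let $D$ be thin, $A$ ample on $W$, and $\Sigma\subset U(\overline{\mathbb Q})$ integral. For every $\epsilon>0$, we have $h_D\le\epsilon h_A+O(1)$ on $\Sigma$ outside a proper closed subset.*

*Proof.* We may assume that $A$ and $A+D$ are very ample. Take a Galois cover of degree $g$ in which $\rho^{-1}(D)$ has $q$ components.

These components are disjoint. Indeed, locally analytically each piece of $Y$ is dominated by a Kummer cover of a polydisc, in which the preimage of $D$ is irreducible. Hence $\rho^*D=E_1+\dots+E_q$ with pairwise disjoint, conjugate Cartier divisors. Put $L=\rho^*A$ and let $E$ be one of the $E_j$. Then
$$\mathcal O(E)|_E=\mathcal O(\rho^*D)|_E,\qquad L^n=gA^n,\qquad L^{n-1}\cdot E=\frac gq\,A^{n-1}\cdot D.$$

Fix an integer $c\ge1$. Since $L$ and $L+\rho^*D$ are base point free, for $0\le l\le cN$ we have
$$h^0(E,NL-lE)\le h^0(E,(N+l)L)\le h^0(E,(1+c)NL).$$
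The restriction sequences to $E$ then give, for all $m\le cN$,
$$\frac{h^0(NL-mE)}{h^0(NL)}\ge1-\frac{cN\,h^0(E,(1+c)NL)}{h^0(NL)}=1-\frac{nc(1+c)^{n-1}A^{n-1}\cdot D}{qA^n}+o(1).$$
Choose the cover with $q$ so large that the last fraction is at most $1/2$. Then $\beta(L,E_j)\ge c/2$ for all $j$.

After enlarging $k$ and $S$, each $x\in\Sigma$ lifts to an $S$-integral point $y\in U'(k)$. Outside a proper closed subset, the Ru–Vojta inequality gives
$$h_D(x)=\sum_jm_S(y,E_j)+O(1)\le\frac4c\,h_A(x)+O(1).$$
Take $c\ge4/\epsilon$. ∎

**Proposition 2.2.** *Let $Z$ be an irreducible variety of positive dimension with a Zariski-dense integral set. Let $\varphi:Z\to\mathbb A^m$ be generically finite onto its image. Then there are a smooth affine curve $C$, a point $p\in\overline C\setminus C$ of its smooth completion, and a morphism $\iota:C\to Z$ such that:*

* *some coordinate of $\varphi\circ\iota$ has a pole at $p$;*
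* *for every complex local system $V$ on $Z(\mathbb C)$, the local monodromy of $\iota^*V$ at $p$ is central in the monodromy group of $\iota^*V$.*

*Proof.* Resolve $Z$ to obtain $U\subset W$ as above, with a dense integral set $\Sigma\subset U$. Let $D_\infty$ be the least effective divisor bounding the poles of the coordinates of $\varphi$. It is big, so $h_A\le c\,h_{D_\infty}+O(1)$ outside a proper closed subset, for some $c>0$.

If every component of $D_\infty$ were thin, Lemma 2.1 would bound $h_A$ on $\Sigma$ outside a proper closed subset. This contradicts Northcott's theorem. So some component $D$ of $D_\infty$ is not thin.

Choose $U'\to U$ with the largest possible number of components over $D$, and let $E\subset Y$ be one of them. In every connected Galois cover of $U'$, exactly one prime divisor lies over $E$. Its decomposition group is therefore the whole Galois group. Inertia is central in the decomposition group, because the residue field has characteristic zero and contains all roots of unity.

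Thus a small loop $\gamma$ around $E$ is central in every finite quotient of $\pi_1(U'(\mathbb C))$. Finitely generated linear groups are residually finite, so $\gamma$ is central in the image of every complex linear representation.

Take a curve in $Y$ meeting $E$ transversally at a general point $p$, and let $C$ be a smooth affine open part of its intersection with $U'$. ∎

Let $\pi:\mathcal X\to Z$ be smooth and let $u:\mathcal X\to T$ be a morphism. Call the family *uniform* if $R^i\pi_!u^*\mathcal L$ is a local system on $Z(\mathbb C)$ for every $i$ and every rank one local system $\mathcal L$ on $T(\mathbb C)$. This property is stable under base change. It holds if $\mathcal X$ is the complement of a relative normal crossings divisor in a smooth proper $Z$-scheme.

## 3. Central monodromy and critical points

Call $\xi\in\overline{\mathbb Q}^{\,r}$ *independent* if its coordinates are linearly independent over $\mathbb Q$. Independent vectors are Zariski dense. Put $\eta_\xi=\sum_l\xi_l\,du_l/u_l$.

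Let $X$ be smooth and affine of dimension $n$, with a morphism $u:X\to T$. Consider the following condition, which holds whenever $u$ is a closed immersion.

**(B)** $X$ has a simple normal crossings compactification in which every boundary component $D$ satisfies $\operatorname{ord}_D(u)\ne0$ in $\mathbb Z^r$.

Under (B), for independent $\xi$, the form $\eta_\xi$ has nonzero residue along every boundary component. As a logarithmic form it therefore has no zero on the boundary. Its zero scheme $\operatorname{Crit}_\xi(X)$ is complete and affine, hence finite. The logarithmic Gauss–Bonnet formula gives, as in [Hu],
$$\operatorname{length}\operatorname{Crit}_\xi(X)=(-1)^n\chi(X).\tag{1}$$

Now let $C$ be a smooth affine curve and $p\in\overline C\setminus C$. Put $K=\overline{\mathbb Q}(C)$, and extend $\operatorname{ord}_p$ to a valuation $v$ of $\overline K$. Let $\pi:\mathcal X\to C$ be smooth and affine of relative dimension $n$, with a morphism $u:\mathcal X\to T$. Assume that the generic fibre $X/K$ satisfies (B), and assume:

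**(C)** For every rank one local system $\mathcal L$ on $T(\mathbb C)$, the local monodromy of $R^n\pi_!u^*\mathcal L$ at $p$ is central in its monodromy group.

We shrink $C$ freely. In particular, we assume that the compactification in (B) extends to a relative one over $C$.

Introduce variables $s=(s_1,\dots,s_r)$ and set
$$d_s=d+\sum_l s_l\frac{du_l}{u_l}\wedge,\qquad M=\Omega^n(X)[s]\big/d_s\Omega^{n-1}(X)[s],\qquad H=M\otimes_{K[s]}K(s).$$
For $m\in\mathbb Z^r$, the shift $\tau_m(g(s)\omega)=g(s+m)u^m\omega$ acts on $M$ and $H$. The $s_l$ and the $\tau_m$ generate the ring $\mathcal D_T$ of differential operators on $T_K$, with $\tau_m=u^m$ and $s_l=-u_l\partial/\partial u_l$. By the de Rham description of direct images, $M$ is the $\mathcal D_T$-module $\mathcal H^0u_+\mathcal O_X$.

For independent $\xi$, change variables by
$$s=\xi/\hbar+s',\qquad s'=(0,s_2',\dots,s_r').$$
Let $\Lambda_\xi\subset H$ be the span of $\Omega^n(X)$ over the discrete valuation ring $K(s')[\hbar]_{(\hbar)}$. Put
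$$J_\xi=\Omega^n(X)/\eta_\xi\wedge\Omega^{n-1}(X).$$
This is an invertible module on $\operatorname{Crit}_\xi(X)$. For $a\in\mathbb Q^r$, let $J_{\xi,a}\subset J_\xi\otimes\overline K$ be the summand supported at the critical points $x$ with $v(u(x))=a$.

**Proposition 3.1.** *There is a finite decomposition $H=\bigoplus_{a\in\mathbb Q^r}H_a$ into $K(s)$-subspaces stable under all shifts, with the following property. For every independent $\xi$, the module $\Lambda_\xi$ is a lattice with reduction $J_\xi\otimes K(s')$ modulo $\hbar$. After extension of scalars to $\overline K(s')$, the reduction of $\Lambda_\xi\cap H_a$ is $J_{\xi,a}\otimes\overline K(s')$.*

*Proof.* **Step 1: the connection.** Let $t$ be a uniformizer at $p$ and put $\theta=t\,d/dt$. Lift $\theta$ to a vector field $\tilde\theta$ on the affine variety $\mathcal X$. The Gauss–Manin connection on $H$ is
$$\nabla[\omega]=\Big[\operatorname{Lie}_{\tilde\theta}\omega+\sum_ls_l\frac{\tilde\theta u_l}{u_l}\,\omega\Big].\tag{2}$$
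It commutes with the shifts.

Embed $\overline{\mathbb Q}(s)$ in $\mathbb C$ by choosing algebraically independent values of the $s_l$. We use Deligne's comparison and regularity theorems [De, II, §§6–7]. They show that the resulting connection $H_{\mathbb C}$ is finite dimensional and regular singular. Its local system is $R^n\pi_*u^*\mathcal L$ for a rank one $\mathcal L$. By (C) and Poincaré duality, its local monodromy at $p$ is central.

**Step 2: the exponents at $p$ have the form $a\cdot s+b$, with $a\in\mathbb Q^r$ and $b\in\overline{\mathbb Q}$.** Let $Q(s,y)$ be the characteristic polynomial of the residue on a $\nabla$-stable lattice at $p$. Applying $\tau_m$ gives another such lattice, with polynomial $Q(s+m,y)$. Exponents modulo $\mathbb Z$ do not depend on the lattice. So the shifts permute the monic irreducible factors of $Q$, taken up to integer translations of $y$.

For each factor $Q_i$ there are thus a subgroup of finite index in $\mathbb Z^r$ and a vector $a\in\mathbb Q^r$ such that
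$$Q_i(s+m,y+a\cdot m)=Q_i(s,y)$$
for all $m$ in that subgroup. The rational function $Q_i(s,y+a\cdot s)$ is periodic in $s$, hence independent of $s$. Being monic and irreducible in $y$, it equals $y-b$.

**Step 3: the decomposition.** The chosen values of the $s_l$ are algebraically independent. Exponents with different $a$ therefore give different eigenvalues of the local monodromy. Since that monodromy is central, its generalized eigenspaces are sub-local systems.

By the Riemann–Hilbert correspondence, $H_{\mathbb C}=\bigoplus_aH_{\mathbb C,a}$, where $H_{\mathbb C,a}$ is the largest subconnection with exponents in $a\cdot s+\overline{\mathbb Q}$. This description is invariant under $\operatorname{Aut}(\mathbb C/\overline{\mathbb Q}(s))$. Hence the decomposition descends to $H=\bigoplus H_a$. Each set $a\cdot s+\overline{\mathbb Q}$ is stable under shifts, so each $H_a$ is too.

**Step 4: the lattice at $\hbar=0$.** Fix $\xi$ and put $R=\overline{\mathbb Q}(s')[\hbar]_{(\hbar)}$. Consider $\Omega^\bullet(\mathcal X/C)\otimes R$ with differential $\hbar d_s$.

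On the relative compactification, the logarithmic subcomplex is quasi-isomorphic to the complex with arbitrary poles. To see this, raise the pole order along one boundary component $D$ at a time. Let $z$ be a local coordinate defining $D$. On each successive quotient, contraction with $z\,\partial/\partial z$ is a homotopy from zero to multiplication by
$$\xi\cdot\operatorname{ord}_D(u)+\hbar\big(s'\cdot\operatorname{ord}_D(u)-e\big)$$
for some integer $e$. This is a unit of $R$ by (B), so the quotient is acyclic.

The cohomology of our complex is therefore finitely generated over $\mathcal O(C)\otimes R$. Modulo $\hbar$, the complex is the Koszul complex of $\eta_\xi$. That complex is exact below degree $n$, because the critical scheme has codimension $n$. So the top cohomology has no $\hbar$-torsion. It follows that $\Lambda_\xi$ is a lattice with reduction $J_\xi\otimes K(s')$.

By (2), $\hbar\nabla$ preserves $\Lambda_\xi$ and reduces to multiplication by $w=\sum_l\xi_l\,\tilde\theta u_l/u_l$. At a critical point $x\in X(\overline K)$, the form $\eta_\xi$ kills vertical vectors. Hence
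$$w(x)=\sum_l\xi_l\frac{\theta(u_l(x))}{u_l(x)}\equiv\xi\cdot v(u(x))\tag{3}$$
modulo the maximal ideal of $v$, as one sees from Puiseux expansions.

**Step 5: comparison of $t=0$ and $\hbar=0$.** Let $\mathcal A$ be the local ring of $\overline C\times\operatorname{Spec}R$ at $(p,\hbar=0)$. It is regular of dimension two, with parameters $t,\hbar$.

Let $N'$ be the intersection of $H_a$ with the $\mathcal A[1/t]$-span of $\Omega^n(\mathcal X/C)$. By Step 4 it is a lattice over the principal ideal domain $\mathcal A[1/t]$. Let $N''\subset H_a$ be a $\nabla$-stable lattice over $\mathcal A_{(t)}$. Then $N=N'\cap N''$ is a finitely generated reflexive $\mathcal A$-module, hence free. It is stable under $\hbar\nabla$, and
$$N_{(t)}=N'',\qquad N_{(\hbar)}=\Lambda_\xi\cap H_a.$$

Consider the matrix of $\hbar\nabla$ in a basis of $N$. Modulo $t$, its eigenvalues have the form
$$\hbar(a\cdot s+b)=a\cdot\xi+\hbar(a\cdot s'+b).$$
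Modulo $(t,\hbar)$, its only eigenvalue is thus $a\cdot\xi$. So every eigenvalue of $w$ on the reduction of $\Lambda_\xi\cap H_a$ is congruent to $a\cdot\xi$.

By (3) and the independence of $\xi$, this reduction lies in $J_{\xi,a}\otimes\overline K(s')$. Since $\sum_a\dim H_a=\dim J_\xi$, all these inclusions are equalities. ∎

**Corollary 3.2.** *Suppose in addition that $X$ is geometrically connected and $u:X\to T_K$ is a closed immersion. Then there is $a\in\mathbb Q^r$ such that $v(u(x))=a$ for every independent $\xi$ and every $x\in\operatorname{Crit}_\xi(X)(\overline K)$.*

*Proof.* By Kashiwara's equivalence [HTT, §1.6], $M=u_+\mathcal O_X$ is a simple $\mathcal D_T$-module. A nonzero shift-stable subspace of $H$ has nonzero preimage in $M$. That preimage is a submodule, so the subspace is all of $H$. Hence at most one $H_a$ is nonzero. ∎

## 4. Subvarieties of tori

The following lemma is a standard piece of conormal geometry.

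**Lemma 4.1.** *Let $X\subset T$ be smooth, closed and irreducible. If $\chi(X)\neq0$, the union of the $\operatorname{Crit}_\xi(X)$ over independent $\xi$ is dense in $X$. If $\chi(X)=0$, then $X$ is stable under a subtorus of positive dimension.*

*Proof.* The conormal variety
$$\mathcal N=\{(x,\xi)\in X\times\mathbb A^r:\eta_\xi|_{T_xX}=0\}$$
is a vector bundle over $X$, of total dimension $r$. By (1), the map $\mathcal N\to\mathbb A^r$ is dominant exactly when $\chi(X)\ne0$. In that case the preimage of the dense set of independent vectors is dense in $\mathcal N$. This proves the first assertion.

Otherwise the closure $I$ of the image has codimension $c>0$, and the general fibre has dimension $c$. The form $\sum\xi_l\,du_l/u_l$ vanishes on $\mathcal N$, and hence so does $\sum d\xi_l\wedge du_l/u_l$. Every tangent space to the fibre over a general $\xi\in I$ therefore equals the annihilator of $T_\xi I$ in $\operatorname{Lie}T$.

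The components of that fibre are thus translates of a subtorus of dimension $c$. Such translates cover a dense open subset of $X(\mathbb C)$. There are only countably many subtori, so one of them stabilizes $X$. ∎

**Proof of Theorem 2.** The conditions of the theorem define a $T$-stable open subscheme $B$ of a Hilbert scheme of $P$. For a point $z$ of $B$, let $X_z$ be the intersection of the corresponding subscheme with $T$. It is smooth and irreducible, and it determines $z$. By transversality, the family of the $X_z$ is uniform.

*Reduction to nonzero Euler characteristic.* The action of $T$ on the Hilbert scheme is linearizable. So only finitely many subtori occur as identity components of stabilizers. Fix one, $T'$, and write $T=T'\times T''$. Let $B'$ be a connected component of the reduced fixed locus of $T'$ in $B_{\overline{\mathbb Q}}$, containing a point whose stabilizer has identity component $T'$. It suffices to treat the points of $B(\mathcal O_S)$ lying in $B'$.

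Over $B'$ we have $X_z=T'\times X_z''$. The family of the $X''_z\subset T''$ is smooth, and it is uniform by the Künneth formula. Hence $\mu=|\chi(X''_z)|$ is constant on $B'$. It is positive by Lemma 4.1.

*Functions on $B'$.* From now on $\xi$ denotes an independent vector for $T''$. The relative critical scheme of $\eta_\xi$ is a relative complete intersection with finite fibres, so it is flat over $B'$. Its fibres have constant length $\mu$ by (1), so it is finite over $B'$ [DR, II.1.19].

For each character $u^m$ of $T''$ we therefore get a regular function
$$\varphi_{\xi,m}(z)=\sum_{x\in\operatorname{Crit}_\xi(X_z'')}u(x)^m,$$
where points are counted with multiplicity. Together these functions determine all the critical sets. By Lemma 4.1 they separate the points of $B'$. By noetherianity, finitely many of them define an injective morphism $\varphi$ from $B'$ to an affine space.

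Fix one $\xi_0$, and let $\nu(z)\in T''$ be the product of the critical points of $\eta_{\xi_0}$ on $X_z''$, with multiplicity. Then $\nu:B'\to T''$ is a morphism, and $\nu(tz)=t^\mu\nu(z)$ for $t\in T''$.

*Every integral subset of $\nu^{-1}(1)$ is finite.* Otherwise, apply Proposition 2.2 to $\varphi$ on a positive-dimensional component of its closure. The family over the resulting curve satisfies (B) and (C). By Corollary 3.2, all critical points, for all $\xi$, have the same valuation $a$ at $p$. Since $\nu=1$, we get $\mu a=0$. Thus every $\varphi_{\xi,m}$ is regular at $p$, a contradiction.

*Conclusion.* Let $z$ run over $B(\mathcal O_S)\cap B'$. The coordinates of $\nu(z)^{\pm1}$ have bounded denominators, so the $\nu(z)$ lie in a finitely generated group. Choose $t_z\in T''(\overline{\mathbb Q})$ with $t_z^\mu=\nu(z)^{-1}$. The $t_z$ also lie in a finitely generated group. So the points $t_zz$ form an integral subset of $\nu^{-1}(1)$, which is finite. Hence the points $z$ lie in finitely many $T''(\overline{\mathbb Q})$-orbits.

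Fix one of these points $z_0$, and suppose that $z=tz_0$ is another. For $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/k)$, the element $\sigma(t)/t$ stabilizes $z_0$. Its $\mu$-th power is therefore $1$, and so $t^\mu\in T''(k)$.

The coordinates of $t^{\mu}=\nu(z)/\nu(z_0)$ and of its inverse have bounded denominators over $\mathcal O_S$. So $t^\mu$ lies in finitely many cosets of $T''(\mathcal O_S)$. That group is finitely generated, so $t$ also lies in finitely many of its cosets. ∎

**Proof of Theorem 1.** Choose $P$ with fan refining the normal fan of $\Delta$. Laurent polynomials supported in $\Delta$ are the sections of a globally generated line bundle on $P$. The restriction of $f$ to a torus orbit is, up to a monomial, one of the $f_\Gamma$. Good reduction thus says that the divisor of $f$ is smooth over $\mathcal O_S$ and transversal to all orbits.

Its geometric fibres are connected, since the line bundle defines a morphism with image of dimension $\dim\Delta\ge2$. The divisor determines $f$ up to a unit. Apply Theorem 2. ∎

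## 5. Polynomials in several variables

Now take $r=1$, $\xi=1$, $\hbar=1/s$ and $\tau=\tau_1$. For a polynomial $f$ we use $X=\{f\ne0\}\subset\mathbb A^n$ and $u=f$.

Suppose that $X_f$ and the hypersurface defined by $f_d$ are smooth. Then $X_f$ and the hyperplane at infinity form a normal crossings boundary, along which $f$ has orders $1$ and $-d$. So (B) holds, and every family of such polynomials is uniform.

The module $M$ need no longer be simple. We replace simplicity by the theorem of Gabrielov and Lazzeri that the Dynkin diagram of an isolated hypersurface singularity is connected [AGV, §3.2]. It says that a distinguished basis of vanishing cycles cannot be divided into two nonempty, mutually orthogonal subsets.

We also need an elementary form of stationary phase. Write $\Phi_c$ for vanishing cycles at $c\in\mathbb C^\times$.

**Lemma 5.1.** *Let $N$ be a regular holonomic $\mathcal D$-module on $\mathbb G_{m,\mathbb C}$. Let $\Lambda\subset N\otimes_{\mathbb C[s]}\mathbb C(s)$ be a lattice over $\mathbb C[\hbar]_{(\hbar)}$, stable under $\tau^{\pm1}$. Then the characteristic polynomial of $\tau$ on $\Lambda/\hbar\Lambda$ is $\prod_c(y-c)^{\dim\Phi_cN}$.*

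*Proof.* Since $\tau(\hbar)\equiv\hbar\bmod\hbar^2$, the usual Jordan–Hölder argument shows that the characteristic polynomial does not depend on the lattice. Both sides are multiplicative in exact sequences.

A simple regular module is either $\mathcal D/\mathcal D(\tau-c)$, or a quotient of $\mathcal D/\mathcal DQ$ by a module with finite support. Here $Q$ is an operator of minimal order killing a generator. So it suffices to treat $\mathcal D/\mathcal DQ$ with $Q=\sum_{j\le l}p_j(\tau)s^j$ Fuchsian at $0$ and $\infty$. This includes the case $Q=\tau-c$.

Normalize $p_l$ to be a polynomial of degree $e$ with nonzero constant term. The Fuchs condition gives $Q=\sum_{i=0}^eq_i(s)\tau^i$, where $\deg q_i\le l$, with equality for $i=0$ and $i=e$. Thus $1,\tau,\dots,\tau^{e-1}$ span a stable lattice with reduction $\mathbb C[\tau]/(p_l)$. Finally, $\operatorname{ord}_cp_l$ is the multiplicity of the cotangent fibre at $c$ in the characteristic cycle, which equals $\dim\Phi_c$. ∎

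**Proposition 5.2.** *Suppose that a family of polynomials as above, over a curve $C$, satisfies (C). Then all critical values of the generic member $f\in K[x]$ have the same valuation.*

*Proof.* Let $\Sigma_1$ be the set of critical values of some valuation $a$, and $\Sigma_2$ the set of the others. Suppose that both are nonempty. Let $M_1\subset M$ be the preimage of $H_a$. Extend scalars along an embedding $\overline K\subset\mathbb C$.

The shift $\tau$ preserves $\Lambda_\xi$ and acts on $J_\xi$ as multiplication by $f$. Proposition 3.1 and Lemma 5.1 therefore give
$$\Phi_c(M/M_1)=0\quad(c\in\Sigma_1),\qquad\Phi_{c'}(M_1)=0\quad(c'\in\Sigma_2).\tag{4}$$

The module $M$ corresponds to the perverse sheaf ${}^p\mathcal H^0(Rf_*\mathbb C[n])$. Its fibre at a regular value $b$ is $V=H^{n-1}(f^{-1}(b))$. There are no vanishing cycles at infinity, since $f_d$ is nonsingular. Hence
$$\Phi_cM=\bigoplus_{f(x)=c}H^{n-1}(F_x),$$
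where the $F_x$ are the Milnor fibres of the critical points over $c$.

Choose nonintersecting paths in $\mathbb C^\times$ from $b$ to the critical values. The map $\operatorname{can}_c:V\to\Phi_cM$ is restriction. The map $\operatorname{var}_c:\Phi_cM\to V$ is given by the variation isomorphisms $H^{n-1}(F_x)\cong H^{n-1}(F_x,\partial F_x)$ [AGV, §2], followed by extension by zero.

Let $c\in\Sigma_1$ and $c'\in\Sigma_2$. By (4), the image of $\operatorname{var}_c$ lies in the fibre of $M_1$, and $\operatorname{can}_{c'}$ kills that fibre. So $\operatorname{can}_{c'}\circ\operatorname{var}_c=0$. This says that the cycles vanishing over $\Sigma_1$ are orthogonal to those vanishing over $\Sigma_2$.

For small $\varepsilon$, the polynomial $\varepsilon^df(x/\varepsilon)$ is a small deformation of the isolated singularity $f_d$. A further Morse perturbation gives a distinguished basis for $f_d$ divided into two nonempty orthogonal subsets. This contradicts the Gabrielov–Lazzeri theorem. ∎

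Put $\mu=(d-1)^n$. When $f_d$ is nonsingular, the gradient $\operatorname{grad}f:\mathbb A^n\to\mathbb A^n$ is finite and flat of degree $\mu$.

**Lemma 5.3.** *If $f_d$ is nonsingular and all critical values of $f$ vanish, then $f$ is a translate of $f_d$.*

*Proof.* Translate a critical point to the origin. Put $g=d\cdot f-\sum x_i\partial_if$, which has degree at most $d-1$. Its norm
$$G(y)=\prod_{\operatorname{grad}f(x)=y}g(x)$$
is a polynomial in $y$. Since $|\operatorname{grad}f(x)|\gg|x|^{d-1}$ for large $x$, we have $\deg G\le\mu$.

Near each critical point, the Łojasiewicz gradient inequality gives $f=o(|\operatorname{grad}f|)$. So as $y\to0$, every factor of $G$ is $O(|y|)$, and a factor with $x\to0$ is $o(|y|)$. Thus $G=o(|y|^\mu)$, which forces $G=0$. Hence $g=0$, and $f$ is homogeneous. ∎

**Proof of Theorem 3.** Over the variety of polynomials with nonsingular leading form, the critical scheme is finite and flat of degree $\mu$. The barycentre $m(f)$ of the critical points is therefore regular. So are the elementary symmetric functions $c=(c_1,\dots,c_\mu)$ of the critical values. The hypersurface $X_f$ is smooth exactly when $c_\mu(f)\ne0$.

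Let $\mathcal Q$ be the affine subvariety defined by $m(f)=0$ and $c_\mu(f)=1$. Proposition 5.2 has the following consequence.

**(∗)** On a curve $C\to\mathcal Q$ satisfying (C), all critical values have valuation zero. Hence $c$ is regular at $p$.

*Part (1).* Fix the leading form $h$. On the variety $\{f_d=h,\ m(f)=0\}$, the map $c$ is equivariant for the action $f\mapsto\varepsilon^df(x/\varepsilon)$, which has positive weights. By Lemma 5.3, $c^{-1}(0)=\{h\}$. So $c$ is finite. Proposition 2.2 and (∗) now show that every integral subset of $\mathcal Q\cap\{f_d=h\}$ is finite.

For $f$ as in (1), the quantities $m(f)$ and $c_\mu(f)^{\pm1}$ have bounded denominators. The substitution in (1) multiplies $c_\mu$ by $\varepsilon^{-d\mu}$, and translations shift $m$. We may therefore assume that $(m(f),c_\mu(f))$ takes finitely many values. For each value, one fixed substitution over $\overline{\mathbb Q}$ carries the polynomials into an integral subset of $\mathcal Q\cap\{f_d=h\}$. This proves (1).

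*Part (2).* Let $\mathcal Q_1\subset\mathcal Q$ be defined by $\operatorname{disc}(f_d)=1$. Translate $x$, and rescale $f$ and $x$ by roots of fixed order of elements of a finitely generated group. This carries our polynomials into an integral subset of $\mathcal Q_1$.

We divide by $\mathrm{SL}_n$ using a level structure, as in [JL2]. Let $\mathcal Q'\to\mathcal Q_1$ be the finite étale cover parametrizing bases of $H^{n-1}(\{f_d=1\},\mathbb Z/3)$. The stabilizer of $f_d$ in $\mathrm{SL}_n$ is finite. Its representation on $H^{n-1}(\{f_d=1\},\mathbb C)$ is isomorphic to the Jacobian algebra of $f_d$. That algebra contains the linear forms, so the representation is faithful. By Minkowski's lemma it remains faithful modulo $3$.

Thus $\mathrm{SL}_n$ acts freely on $\mathcal Q'$. By Luna's slice theorem, $\mathcal Q'$ is a principal bundle over an affine variety $\mathcal M$. The map $c$ descends to $\mathcal M$. So do all local systems, because $\mathrm{SL}_n(\mathbb C)$ is simply connected. Every curve in $\mathcal M$ lifts to $\mathcal Q'$ after shrinking.

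We claim that $c$ is quasi-finite on the open subset of $\mathcal M$ where the critical points are nondegenerate. Let $f_\lambda$ be a holomorphic family of such polynomials in $\mathcal Q_1$, over a disc, with constant critical values. Then $\partial_\lambda f_\lambda$ vanishes on the critical scheme, which is reduced. So it lies in the Jacobian ideal. The leading forms of the $\partial_if_\lambda$ form a regular sequence, and hence
$$\partial_\lambda f_\lambda=\sum_i\ell_{i,\lambda}\,\partial_if_\lambda$$
with unique polynomials $\ell_{i,\lambda}$ of degree at most one.

Integrating this affine vector field shows that the family lies in one orbit of the affine group. The normalizations defining $\mathcal Q_1$ then put it in one $\mathrm{SL}_n$-orbit. This proves the claim.

By Chevalley–Weil, our polynomials give an integral subset of $\mathcal M$. If it were infinite, $c$ would be generically finite on a positive-dimensional component of its closure. This contradicts Proposition 2.2 and (∗). ∎

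**Proof of Corollary 4.** (1) Let $S$ contain the primes dividing $\delta$. By Theorem 3(1), every solution has the form $\varepsilon^{-d}f_0(\varepsilon x+b)$, with $f_0$ in a finite set of solutions. This substitution multiplies the discriminant by $\varepsilon^{-d\mu}$, so $\varepsilon=\pm1$. Comparing terms of degree $d-1$ shows that $\sum b_i\partial_ih$ has integer coefficients. The $\partial_ih$ are linearly independent, so $b$ lies in finitely many classes modulo $\mathbb Z^n$.

(2) Enlarge $S$ so that $\mathcal O_S$ is principal. We prove finiteness modulo $\mathrm{GL}_{n+1}(\mathcal O_S)$ and units, by induction on $n$. The case $n=2$ is the known case of plane curves [JL1, Theorem 1.1], which rests on Faltings's theorem. For $n\ge3$, we may assume by induction that $F(x_0,\dots,x_{n-1},0)$ is a fixed form. Apply Theorem 3(1) to $F(x_0,\dots,x_{n-1},1)$. ∎
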